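\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bq}{\mathbf q}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\be}{\mathbf e}
\newcommand{\sfs}{\mathsf s}
\newcommand{\sfu}{\mathsf u}
\DeclareMathOperator{\im}{Im}
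\DeclareMathOperator{\re}{Re}

\title{Universal dynamics of full dimension in the planar three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
After reduction by its first integrals, the planar 3-body problem is described by a symplectic map in dimension four. We prove that every symplectic embedding of the 4-ball is approximated, in any $C^\ell$ topology, by a rescaled first return map of this problem, for an open set of masses and angular momenta. The orbits involved are close to parabolic motions. In particular, for suitable masses, the unrestricted problem has KAM tori of maximal dimension which make arbitrarily long excursions towards infinity while their pericenters stay bounded.

The classical construction of universal dynamics needs an unbounded number of parameters, and the 3-body problem has only three. The missing ones are supplied by the times that an orbit spends near different saddles.
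\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Newhouse \cite{New79} discovered that homoclinic tangencies can be dense in open sets of surface diffeomorphisms, and Duarte \cite{Dua08} proved the same for families of area preserving maps. The strongest statement about the complexity found in these \emph{Newhouse domains} is due to Gonchenko, Turaev and Shilnikov \cite{GTS07}. They showed that a generic area preserving map in such a domain is \emph{universal}: its rescaled iterates approximate all the area preserving maps of the disk. Their proof unfolds tangencies of arbitrarily high order, and so it requires arbitrarily many parameters.

In Celestial Mechanics the only parameters are the masses and the first integrals. Newhouse domains associated to parabolic infinity were constructed for the restricted 3-body problem by Garrido, Mart\'in and Paradela \cite{GMP} and by Gorodetski and Kaloshin \cite{GK26}. In \cite{GMP} they are used to obtain elliptic islands arbitrarily far from the primaries. Motivated by a comparison of Arnold between fluids and celestial orbits, and by the universal Euler flows of \cite{BFP}, Garrido and Mart\'in \cite{GM26} then proved that each area preserving embedding of the disk is approximated in a restricted circular $(n+1)$-body problem. They obtain the necessary parameters by letting $n$ grow with the map to be approximated.

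These results deal with a massless body and with maps of dimension two. The \emph{unrestricted} planar problem leads to a map of dimension four, which is known to have hyperbolic sets \cite{GMPS} and symplectic blenders \cite{GP25} near parabolic infinity. Our main result, Theorem~\ref{thm:main}, says that three bodies already produce every symplectic dynamics in this dimension. In other words, any Poincar\'e map, defined on a ball, of any Hamiltonian system with three degrees of freedom can be reproduced in the planar 3-body problem to any prescribed accuracy.

\subsection{The planar 3-body problem as a symplectic map}
We take masses $1-\mu$, $\mu$ and $m$. Let $\bq\in\C$ be the relative position of the first two bodies and let $\bQ\in\C$ be the position of the third one with respect to their center of mass. With $\nu=\mu(1-\mu)$ and $m'=m/(1+m)$, the energy is
\begin{equation}\label{eq:H}
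H=\nu\Big(\frac{|\dot\bq|^2}2-\frac1{|\bq|}\Big)+m'\frac{|\dot\bQ|^2}{2}-m\Big(\frac1{|\bQ|}+\nu W_\mu(\bQ,\bq)\Big),
\end{equation}
where
\[
\nu W_\mu=\frac{1-\mu}{|\bQ+\mu\bq|}+\frac{\mu}{|\bQ-(1-\mu)\bq|}-\frac1{|\bQ|}.
\]
By scaling, all negative energies are equivalent, and we fix $H=-\nu/2$. We also fix the angular momentum, which we write as $\nu+m'\Theta$, and take the quotient by rotations. This leaves a 5-dimensional flow. The points where $|\bQ|$ has a nondegenerate local maximum form a 4-dimensional symplectic section, and we denote by $\mathcal P_{\mu,m,\Theta}$ the return map to it.

We call a point of the section \emph{$(G,\delta)$-cometary} if $|\bQ|>1/\delta$ at the point and at its image and if, in between, $||\bq|-1|<\delta$ and the minimum of $|\bQ|$ differs from $G^2/2$ by less than $\delta$.

\subsection{Main results}
We use renormalizations in the sense of \cite{Tur03}, and we require them to be first return maps.

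\begin{defn}\label{def:ren}
Let $F$ be a symplectic map in dimension four and let $B\subset B'$ be closed balls of $\R^4$, endowed with a constant symplectic form. Let $\Psi$ be an analytic embedding of $B'$ which multiplies the symplectic form by a nonzero constant. Suppose that $F^n\Psi(B)\subset\Psi(B')$ and that $F^j\Psi(B)\cap\Psi(B')=\emptyset$ for $0<j<n$. Then $\Psi^{-1}F^n\Psi:B\to\R^4$ is called a \emph{renormalization} of $F$.
\end{defn}

\begin{thm}\label{thm:main}
There exists $G_0$ with the following property. Let $G\ge G_0$, $\ell\in\mathbb N$ and $\delta>0$, and let $g$ be any $C^\infty$ symplectic embedding into $\R^4$ of a neighborhood of the closed unit ball $\mathbb B\subset\R^4$. Then there is a nonempty open set of parameters $(\mu,m,\Theta)$, with $0<\mu,m<\delta$ and $|\Theta-G|<\delta$, for which $\mathcal P_{\mu,m,\Theta}$ has a renormalization satisfying
\[
\|\Psi^{-1}\mathcal P_{\mu,m,\Theta}^{\,n}\Psi-g\|_{C^\ell(\mathbb B)}<\delta .
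\]
Moreover, all the points of $\mathcal P_{\mu,m,\Theta}^{\,j}\Psi(\mathbb B)$, $0\le j<n$, are $(G,\delta)$-cometary.
\end{thm}

Thus every phenomenon which holds on a $C^\ell$-open set of symplectic maps of the 4-ball takes place in the planar 3-body problem, for an open set of masses. We single out one consequence, a counterpart for the unrestricted problem of the distant islands of \cite{GMP}.

\begin{thm}\label{thm:kam}
For every $G\geq G_0$ and $\delta>0$ there is a nonempty open set of parameters for which $\mathcal P_{\mu,m,\Theta}$ has a totally elliptic periodic orbit, accumulated by a set of positive volume of KAM tori made of $(G,\delta)$-cometary points.
\end{thm}

\begin{rem}
The masses in Theorem~\ref{thm:main} depend on $g$, $\ell$ and $\delta$, and those in Theorem~\ref{thm:kam} depend on $\delta$. We do not prove that a single choice of the masses works for all $g$. Our results do not decide Alekseev's conjecture on the measure of the oscillatory motions, which is the main open problem discussed in \cite{GMP,GK26}.
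\end{rem}

\subsection{How to do without parameters}
An orbit which follows a cycle of $q$ quadratic tangencies is governed by a product of $q$ H\'enon maps. Keeping the cycle costs $q$ parameters. The product, however, depends on $2q-1$ essential parameters. The additional ones are the ratios of the expansions at the saddles, and they are selected for free by choosing $q$ integers. We show that the product family contains a longer cycle, and we iterate. The two remaining dimensions are carried by the eccentricity of the inner binary. When $m$ is small this is an oscillator weakly coupled to the third body, and each passage through a cycle amplifies the coupling to size one.

Several ingredients have a history. The rescaling of a conservative tangency to the H\'enon map is in \cite{MR97,GTS07}, and 4-dimensional versions are in \cite{GTS04}. The ratio of the logarithms of two multipliers is the modulus of Palis \cite{Pal78}, and moduli are used to create secondary tangencies in \cite{GTS07}. That a symmetric pair of tangencies produces two H\'enon maps with a free ratio was found in \cite{DGGLS}. The density of products of polynomial shears is due to Turaev \cite{Tur03}. Our coding of H\'enon orbits is the one of \cite{DN79,AA90}, the limit map of Section~\ref{sec:comet} is a local form of the Kepler map \cite{Pet86}, and the Melnikov potentials which appear there were computed in \cite{DKRS}.

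\subsection{Organization of the article}
Section~\ref{sec:outline} reduces the theorems to three propositions. In Section~\ref{sec:shil} we construct the Shilnikov maps of a weakly coupled saddle, and in Section~\ref{sec:ren} we use them to renormalize near a cycle of tangencies. Such cycles are created in Section~\ref{sec:sec}, and Section~\ref{sec:henon} finds them in products of H\'enon maps. Section~\ref{sec:comet} deals with the 3-body problem. Two computations are left to the appendices.

\section{Outline of the proof}\label{sec:outline}

\subsection{Limits of renormalizations}
Let $\FF$ be a set of symplectic maps. We denote by $\RR(\FF)$ the set of polynomial symplectic automorphisms $g$ of $\R^4$, for some constant symplectic form, with the following property. For all closed balls $B,B'$ with $B\cup g(B)\subset\operatorname{int}B'$ and all $\ell$, the map $g|_B$ is a $C^\ell$ limit of renormalizations, with these balls, of elements of $\FF$.

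The set $\RR(\FF)$ is invariant under affine conjugacies which multiply the form by a constant. It is also closed under $C^\infty$ convergence on compact sets. Here the forms may vary, as long as they converge to a symplectic form.

\begin{lem}\label{lem:trans}
If $\FF'\subset\RR(\FF)$, then $\RR(\FF')\subset\RR(\FF)$.
\end{lem}
\begin{proof}
Let $\Phi^{-1}g^k\Phi$ be a renormalization of $g\in\FF'$ on balls $B,B'$, with image in $\operatorname{int}B'$. Take a ball $B_1$ whose interior contains $\Phi(B')$ and the sets $g^j\Phi(B)$, $0\le j\le k$. If $\Psi^{-1}F^n\Psi$ is close enough to $g$ on $B_1$, then $(\Psi\Phi)^{-1}F^{nk}\Psi\Phi$ is close to $\Phi^{-1}g^k\Phi$. It is a first return map by Definition~\ref{def:ren} applied to $F$, and because the compact sets $g^j\Phi(B)$, $0<j<k$, are disjoint from $\Phi(B')$.
\end{proof}

\subsection{Weakly coupled families and model maps}
We identify $\R^2$ with $\C$ by $\zeta=\zeta_1+i\zeta_2$. Whenever we extend a map holomorphically, $\zeta$ is regarded as a pair of real variables.

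\begin{defn}
A \emph{weakly coupled family} is a real-analytic family of maps $F_{\ba,\eta}(w,\zeta)$, where $w$ lies in a surface with area form $\Omega$ and $\zeta\in\C$. It is defined on any given bounded set of $\zeta$ when $|\eta|$ is small, it preserves $\Omega+\eta\,d\zeta_1\wedge d\zeta_2$, and
\[
F_{\ba,0}(w,\zeta)=\big(f_\ba(w),\ e^{i\omega_\ba(w)}\zeta+V_\ba(w)\big).
\]
We call $f_\ba$ the \emph{base map}. We write $\RR(F)=\RR(\{F_{\ba,\eta}:\eta>0\})$.
\end{defn}

Given $q$-periodic real sequences $a_n$, $b_n\ne0$, $\phi_n$, $\varrho_n>0$, and a number $\gamma$, consider the recurrence
\begin{equation}\label{eq:model}
\begin{aligned}
b_{n-1}X_{n-1}+b_nX_{n+1}&=X_n^2-a_n+\gamma\varrho_n\im Z_n,\\
Z_{n+1}-\tfrac12\varrho_{n+1}X_{n+1}&=e^{i\phi_n}\big(Z_n+\tfrac12\varrho_nX_n\big),
\end{aligned}
\end{equation}
with $X_n\in\R$, $Z_n\in\C$. Put $Y_n=\frac12(b_{n-1}X_{n-1}-b_nX_{n+1})$. One step of \eqref{eq:model}, in the variables $(X,Y,Z)$, is a composition of the linear map $(-Y/b_n,\,b_nX,\,e^{i\phi_n}Z)$, of shears $(X,\,Y+p(X),\,Z)$, and of maps
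\begin{equation}\label{eq:K}
\KK_v(X,Y,Z)=\big(X,\ Y-\gamma\im(\bar vZ),\ Z+vX\big).
\end{equation}
All of them preserve $\Omega_\gamma=dX\wedge dY+\gamma\,dZ_1\wedge dZ_2$. We call the composition of $q$ steps a \emph{model map}, and we let $\HH_q$ be the set of model maps with $\gamma>0$ and $\varrho_n\equiv1$. The model maps form a weakly coupled family, with $\eta=\gamma$, whose base is a product of $q$ H\'enon maps.

The following conjugacies multiply the form by a constant.
\begin{itemize}
\item If $\varrho_n\equiv\varrho$, the change $Z\mapsto Z/\varrho$ replaces $(\gamma,\varrho)$ by $(\gamma\varrho^2,1)$.
\item The change $(X,Y,Z)\mapsto(sX,s^2Y,sZ)$ replaces $(a_n,b_n,\gamma)$ by $(s^2a_n,sb_n,s\gamma)$.
\item The change $Z\mapsto\bar Z$ replaces $(\gamma,\phi_n)$ by $(-\gamma,-\phi_n)$.
\end{itemize}

\subsection{Three propositions}
Let $\FF_{G,\delta}$ be the set of maps $\mathcal P_{\mu,m,\Theta}$ with $0<\mu,m<\delta$ and $|\Theta-G|<\delta$, restricted to the open set of $(G,\delta)$-cometary points. The first proposition is the only place where Newton's equations enter. It is proved in Section~\ref{sec:comet}.

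\begin{prop}\label{prop:entry}
There is $G_0$ such that $\HH_1\subset\RR(\FF_{G,\delta})$ for all $G\ge G_0$ and $\delta>0$.
\end{prop}

The second one, proved in Section~\ref{sec:henon}, is the core of the argument.

\begin{prop}\label{prop:gain}
For every $p\ge1$ we have $\HH_{p+1}\subset\RR(\HH_p)$.
\end{prop}

The third one is a variant of Turaev's theorem and is proved in Appendix~\ref{app:dense}.

\begin{prop}\label{prop:dense}
Every $g$ as in Theorem~\ref{thm:main} is a $C^\ell(\mathbb B)$ limit of maps which are conjugate, by affine symplectic maps, to elements of $\bigcup_q\HH_q$.
\end{prop}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:kam}}
By Propositions~\ref{prop:entry} and~\ref{prop:gain} and Lemma~\ref{lem:trans}, $\HH_q\subset\RR(\FF_{G,\delta})$ for all $q$. Proposition~\ref{prop:dense} then gives a parameter value and a renormalization as in Theorem~\ref{thm:main}. The section has canonical coordinates in which the return map depends analytically on the parameters (Section~\ref{sec:red}). So the same $\Psi$ and $n$ work for nearby parameters.

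For Theorem~\ref{thm:kam}, let $g$ be the time-one map of $\alpha_1I_1+\alpha_2I_2+I_1^2+I_2^2$, where $I_j=(x_j^2+y_j^2)/2$ and $\alpha_1,\alpha_2,2\pi$ are rationally independent. Every analytic symplectic map $C^4$-close to $g$ has a totally elliptic fixed point with no resonances up to order four and with nondegenerate twist. The KAM theorem applies to it. \qed

\section{Shilnikov maps of a weakly coupled saddle}\label{sec:shil}

Let $P$ be a saddle fixed point of the base map $f_\ba$, with unstable multiplier $\lambda=\lambda(\ba)$. At $\ba=\ba_*$, fix points $z\in W^s(P)$ and $z'\in W^u(P)$ different from $P$. Around them take area preserving charts $(x,y)$ and $(x',y')$ in which these manifolds are graphs $y=s(x;\ba)$ and $y'=u(x';\ba)$. We consider orbit segments $w_0=(x,y),\dots,w_n=(x',y')$ which follow the orbit of $z$ to $P$ and then the orbit of $z'$.

\begin{lem}\label{lem:base}
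For $n$ large and $(x,x',\ba)$ in a fixed complex neighborhood, there is a unique such segment of $f_\ba$. It depends holomorphically on $(x,x',\ba)$ and, uniformly,
\begin{equation}\label{eq:base}
y=s(x)+\lambda^{-n}\big(\chi^+(x,x')+o(1)\big),\qquad y'=u(x')+\lambda^{-n}\big(\chi^-(x,x')+o(1)\big),
\end{equation}
where $\chi^\pm$ and $\partial_{x'}\chi^+$ do not vanish. Moreover, $\partial_xw_j=\OO(\lambda^{-j})$ and $\partial_{x'}w_j=\OO(\lambda^{j-n})$. The point $w_j$ is $\OO(\lambda^{j-n})$-close to $f^j(x,s(x))$ and $\OO(\lambda^{-j})$-close to $f^{j-n}(x',u(x'))$.
\end{lem}
\begin{proof}
By Moser's theorem \cite{Mos56}, there are area preserving coordinates $(\mathrm u,\mathrm v)$ near $P$, holomorphic also in $\ba$, in which $f_\ba=(\mathrm u/\Lambda(\mathrm{uv}),\Lambda(\mathrm{uv})\mathrm v)$ with $\Lambda(0)=\lambda$. The segment with first abscissa $\mathrm u$ and last ordinate $\mathrm v$ is
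\[
w_j=\big(\mathrm u\Lambda(I)^{-j},\ \mathrm v\Lambda(I)^{j-n}\big),\qquad\text{where}\quad I=\mathrm{uv}\,\Lambda(I)^{-n}.
\]
The equation for $I$ is a contraction, and it gives $\Lambda(I)^{-n}=\lambda^{-n}(1+\OO(n\lambda^{-n}))$. Fixed numbers of iterates join $z$ and $z'$ to this chart. Near $z$, the function $\mathrm v$ is a nonvanishing multiple of $y-s(x)$, and $\mathrm u$ is a nonvanishing coordinate on $W^s(P)$. The symmetric statement holds near $z'$. The implicit function theorem now gives all the claims.
\end{proof}

Let $A$ be the fiber map $\zeta\mapsto e^{i\omega}\zeta+V$ over $P$ at $\ba_*$. Assume that $\omega\notin2\pi\Z$, so that $A$ is a rotation about a point. Let $\mathsf F^j_w$ be the fiber map of $F_{\ba_*,0}^j$ over $w$. The limits
\[
\mathsf S_x=\lim_{j\to\infty}A^{-j}\mathsf F^j_{(x,s(x))},\qquad \mathsf U_{x'}=\lim_{j\to\infty}\mathsf F^j_{f^{-j}(x',u(x'))}A^{-j}
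\]
converge exponentially fast, also for complex $x,x'$. For real $x,x'$ they are orientation preserving isometries of $\C$. In the next lemma $\lambda$ and $\chi^\pm$ are evaluated at $\ba_*$.

\begin{lem}\label{lem:pass}
Fix $K>0$. For $n$ large, complex $x,x'$ as above, $|\zeta|\le K$, $|\ba-\ba_*|\le n^{-2}$ and $|\eta|\le K|\lambda|^{-n}$, there is a unique segment of $F_{\ba,\eta}$ from $(x,y,\zeta)$ to $(x',y',\zeta')$ of the above type. It depends holomorphically on the data and, uniformly,
\begin{equation}\label{eq:pass}
\begin{aligned}
y&=s(x;\ba)+\lambda^{-n}\chi^+(x,x')+\eta\,S(x,\zeta)+o(\lambda^{-n}),\\
y'&=u(x';\ba)+\lambda^{-n}\chi^-(x,x')+\eta\,U(x',\zeta')+o(\lambda^{-n}),\\
\zeta'&=\mathsf U_{x'}A^n\mathsf S_x\zeta+o(1),
\end{aligned}
\end{equation}
for certain holomorphic functions $S$ and $U$.
\end{lem}
\begin{proof}
Moving $\ba$ by $n^{-2}$ changes $\lambda^n$, and any product of at most $n$ fiber maps, by a relative error $\OO(1/n)$. So for $\eta=0$ the claim follows from Lemma~\ref{lem:base}.

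Write the base component of $F_{\ba,\eta}$ as $f_\ba(w)+\eta\Phi(w,\zeta,\eta)$. The linearized base equation has the solutions $\partial_xw_j$ and $\partial_{x'}w_j$, whose Wronskian is $\partial_{x'}y\asymp\lambda^{-n}$. Hence its Green function, for the boundary conditions $\delta x=\delta x'=0$, is $\OO(|\lambda|^{-|j-k|})$. If $\eta$ and the displacements $\delta w_j$ are $\OO(1/n)$, the sequence $\zeta_j$ stays bounded, and it depends on $(\delta w_j)$ with Lipschitz constant $\OO(n)$. Therefore, for complex $|\eta|\le c/n$ with $c$ small, the boundary value problem is a contraction. Its solution has $\delta w_j=\OO(\eta)$ and $\delta\zeta_j=\OO(n\eta)$.

This proves the third line of \eqref{eq:pass}. By Cauchy estimates, $y=y|_{\eta=0}+\eta\,\partial_\eta y|_{\eta=0}+\OO(n\eta^2)$. At $\eta=0$, the invariance of $\Omega$ shows that $\Omega(\partial_xw_j,\partial_\eta w_j)$ increases by $\Omega(\partial_xw_{j+1},\Phi(w_j,\zeta_j,0))$ at step $j$. This quantity equals $\partial_\eta y$ for $j=0$. It vanishes for $j=n$, where both vectors are vertical. Thus
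\[
\partial_\eta y=-\sum_{j=0}^{n-1}\Omega\big(\partial_xw_{j+1},\Phi(w_j,\zeta_j,0)\big).
\]
The terms are $\OO(\lambda^{-j})$, and each of them converges, as $n\to\infty$, to a function of $(x,\zeta)$ alone. This gives the first line. The second one is the same statement for the inverse map.
\end{proof}

\section{Renormalization near a cycle of tangencies}\label{sec:ren}

Suppose that an arc $y=s(x;\ba)$ of a stable manifold and an arc $y=u(x;\ba)$ of an unstable manifold are tangent for some $\ba$. The tangency is \emph{quadratic} if $c=\frac12\partial_x^2(s-u)\ne0$. Its \emph{splitting} $\Delta(\ba)$ is then the critical value of $s-u$, which is an analytic function.

\subsection{Normalization of the limit}
\begin{lem}\label{lem:norm}
Consider the $q$-periodic recurrence
\begin{equation}\label{eq:gen}
\begin{aligned}
b_{j-1}X_{j-1}+b_jX_{j+1}&=c_jX_j^2+d_jX_j+M_j+\gamma\im(\bar v_jZ_j),\\
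Z_{j+1}-\sfu_{j+1}X_{j+1}&=e^{i\phi_j}(Z_j+\sfs_jX_j),\qquad v_j=\sfs_j+\sfu_j,
\end{aligned}
\end{equation}
with $b_j,c_j,v_j\ne0$ and $\sum\phi_j\notin2\pi\Z$. Its period map is affinely symplectically conjugate to a model map with the same $\gamma$ and with
\[
\varrho_j=|v_j||c_j|^{-1/3},\qquad b_j'=b_j(c_jc_{j+1})^{-1/3},\qquad a_j=-c_j^{-1/3}M_j+e_j .
\]
Here $e_j$ does not depend on $M$. The new angles differ from the $\phi_j$ by constants which depend only on the $v_j$ and $c_j$ and add up to zero.

If $q=2$ and \eqref{eq:gen} is invariant under $(X_j,Z_j)\mapsto(X_{3-j},-\bar Z_{3-j})$, then $\varrho_1=\varrho_2$ and $a_1=a_2$.
\end{lem}
\begin{proof}
The invariant form is $b_j\,dX_{j+1}\wedge dX_j+\gamma\,d\tilde Z_1\wedge d\tilde Z_2$, where $\tilde Z=Z_j+\sfs_jX_j$. It keeps this expression under the following four changes.
\begin{enumerate}
\item Replace $Z_j$ by $Z_j+\frac12(\sfs_j-\sfu_j)X_j$. This makes $\sfs_j=\sfu_j=v_j/2$ and changes only $d_j$.
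\item Replace $X_j$ by $c_j^{1/3}X_j$, and multiply the first equation by $c_j^{-1/3}$. This makes $c_j=1$ and turns $v_j$ into $v_jc_j^{-1/3}$.
\item Rotate each $Z_j$ so that $v_j>0$.
\item Translate $X_j$ to remove $d_j$. This creates a constant forcing in the second equation. Remove it by translating $Z_j$ along its periodic solution, which exists and is unique because $\sum\phi_j\notin2\pi\Z$.
\end{enumerate}
The result is \eqref{eq:model}. The reflection symmetry means that $c_2=c_1$, $d_2=d_1$, $M_2=M_1$, $\sfs_2=\bar\sfu_1$ and $\sfu_2=\bar\sfs_1$. Each of the four changes preserves it.
\end{proof}

\subsection{The rescaling}
Let $F_{\ba,\eta}$ be a weakly coupled family. A \emph{cycle} at $\ba_*$ consists of saddles $P_j$, $j\in\Z/q\Z$, on distinct periodic orbits of $f_{\ba_*}$, and of quadratic tangencies $z_j\in W^u(P_{j-1})\cap W^s(P_j)$. We work with an iterate $F^N$ whose base fixes all the $P_j$. We denote by $\lambda_j$ their multipliers and by $\omega_j$ their fiber angles, and we assume $\omega_j\notin2\pi\Z$. We write $c_j$ and $\Delta_j$ for the coefficient and the splitting of $z_j$.

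Take a sequence $\eps\to0^+$ and integers $n_j\to\infty$ such that
\begin{equation}\label{eq:adm}
\lambda_j^{-n_j}/\eps\to\kappa_j\ne0,\qquad n_j\omega_j\to\psi_j \pmod{2\pi}.
\end{equation}
By \eqref{eq:pass}, the fiber map from $z_j$ to $z_{j+1}$ tends to an isometry $\mathsf T_j(x,x')$. At the abscissas $x_j^*,x_{j+1}^*$ of the tangency points, its angle is $\phi_j=\psi_j+\text{const}$. Assume that $\sum\phi_j\notin2\pi\Z$. Then these isometries have a unique periodic orbit $(\zeta_j^*)$. We define $\sfs_j$ and $\sfu_j$ by
\begin{equation}\label{eq:su}
\mathsf T_j(x_j^*+X,x_{j+1}^*+X')(\zeta_j^*+Z)=\zeta_{j+1}^*+e^{i\phi_j}(Z+\sfs_jX)+\sfu_{j+1}X'+\OO_2 .
\end{equation}
We call $v_j=\sfs_j+\sfu_j$ the \emph{coupling} at $z_j$, and we assume that $v_j\ne0$.

\begin{prop}\label{prop:resc}
There are constants $B_j\ne0$, depending only on the cycle, with the following property. Consider the model maps with $\varrho_j=|v_j||c_j|^{-1/3}$, with $b_j=B_j\kappa_j$, with the angles given by Lemma~\ref{lem:norm}, and with any $\gamma>0$.
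\begin{enumerate}
\item[(a)] If $d\Delta_1,\dots,d\Delta_q$ are independent at $\ba_*$, these maps belong to $\RR(F)$ for all $(a_1,\dots,a_q)$.
\item[(b)] Suppose that $q=2$ and that $R(x,y,\zeta)=(x,-y,-\bar\zeta)$ conjugates each $F_{\ba,\eta}$ to its inverse. Suppose also that $R$ fixes $P_1$ and $P_2$, that it exchanges $z_1$ and $z_2$, and that $d\Delta_1\ne0$. Then $\varrho_1=\varrho_2$, and these maps belong to $\RR(F)$ whenever $a_1=a_2$.
\end{enumerate}
\end{prop}
\begin{proof}
We put $\eta=\gamma\eps$ and divide the proof into three steps.

\emph{The reference orbit.} Lemma~\ref{lem:pass} gives the ordinate at which the $j$-th passage starts, $y_j^+(x_j,x_{j+1},\zeta_j)$. It also gives the ordinate at which the previous passage ends. We express the latter through the final value of $\zeta$, as $y_j^-(x_{j-1},x_j,\zeta_j)$. Put $D_j=y_j^+-y_j^-$, regarding $x_{j-1},x_j,x_{j+1}$ as separate arguments even when $q\le2$. Then $D_j=s_j(x_j;\ba)-u_j(x_j;\ba)+\OO(\eps)$ on a fixed complex domain.

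Let $n=\max n_j\asymp|\log\eps|$. For $|\ba-\ba_*|\le n^{-2}$ we impose
\begin{equation}\label{eq:ref}
\partial_{x_j}D_j=0,\qquad \text{the $j$-th passage takes $\zeta_j$ to $\zeta_{j+1}$}.
\end{equation}
The limit of this system has the solution $(x_j^*,\zeta_j^*)$. It is nondegenerate because $c_j\ne0$ and $\sum\phi_j\notin2\pi\Z$. So \eqref{eq:ref} has a unique nearby solution $(x_j,\zeta_j)$, holomorphic in $\ba$, and along it $D_j=\Delta_j(\ba)+\OO(\eps)$.

In case (a), given $M\in\R^q$, we can therefore find a real $\ba=\ba_*+\OO(\eps)$ with $D_j=\eps^2M_j$ for all $j$. In case (b), $R$ maps each passage to a passage of the same kind, run backwards. Hence \eqref{eq:ref} is invariant under $(x_j,\zeta_j)\mapsto(x_{3-j},-\bar\zeta_{3-j})$. By uniqueness its solution is symmetric, so $D_2=D_1$, and we can solve $D_1=D_2=\eps^2M_1$.

\emph{The limit.} Near $z_j$ we use the chart
\[
x=x_j+\eps X,\qquad y=y_j^+(x,x_{j+1},\zeta_j)+\eps^2Y,\qquad \zeta=\zeta_j+\eps Z .
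\]
It pulls the symplectic form back to $\eps^3\Omega_\gamma$. We apply Cauchy estimates to \eqref{eq:pass} and use \eqref{eq:su} and \eqref{eq:ref}. On bounded complex sets, the $j$-th passage $(X,Y,Z)\mapsto(X',Y',Z')$ satisfies, up to $o(1)$,
\begin{equation}\label{eq:lim}
\begin{aligned}
Y&=-b_jX'+\mathfrak l(Z),\\
Y'&=\tilde b_jX+\mathfrak l'(Z')-c_{j+1}X'^2-M_{j+1},\\
Z'&=e^{i\phi_j}(Z+\sfs_jX)+\sfu_{j+1}X'.
\end{aligned}
\end{equation}
Here $\mathfrak l,\mathfrak l'$ are real linear forms, and $b_j=-\kappa_j\,\partial_{x'}\chi_j^+(x_j^*,x_{j+1}^*)\ne0$. Since $b_j\ne0$, we can solve for $X'$. So the rescaled passage converges, with all derivatives on compact sets, to a polynomial map $E_j$ which preserves $\Omega_\gamma$.

The last component of the symplectic map $\KK_{\sfu_{j+1}}^{-1}E_j\KK_{\sfs_j}^{-1}$ is $e^{i\phi_j}Z$. Its first two components Poisson commute with it, so they do not depend on $Z$, and they preserve area. By \eqref{eq:K}, this forces
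\[
\mathfrak l(Z)=\gamma\im(\bar\sfs_jZ),\qquad \mathfrak l'(Z')=-\gamma\im(\bar\sfu_{j+1}Z'),\qquad \tilde b_j=b_j .
\]
Eliminating $Y$ from \eqref{eq:lim} gives \eqref{eq:gen} with $d_j=0$. In case (b) this recurrence inherits the reflection symmetry. Lemma~\ref{lem:norm} now identifies $E_q\cdots E_1$ with the desired model map.

\emph{First return.} As $\eps\to0$, the base projections of these orbits converge to the union of the orbits of the $z_j$ and the $P_j$. These orbits are distinct, so the chart at $z_1$ is visited only at the first and last iterates.
\end{proof}

\subsection{Free choice of the ratios and the angles}
Write $L_j=\log|\lambda_j|$.

\begin{lem}\label{lem:kron}
Consider a sequence of cycles, indexed by $k$, with $\lambda_j<0$, with the $L_j$ bounded, and with all the $\omega_j$ equal to a fixed $\omega$. Suppose that, for every nonzero $(r,r')\in\Z^{2q}$, the relation
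\begin{equation}\label{eq:rel}
\sum_j\frac{\pi r_j+\omega r_j'}{L_j}=0
\end{equation}
holds for only finitely many $k$. Let $\delta>0$. If $k$ is large, then any $(\kappa_j,\psi_j)\in((\R\setminus\{0\})\times\T)^q$ is approximated by limits \eqref{eq:adm}, with the right signs of $\kappa_j$ and with errors less than $\delta$ in $\log|\kappa_j|$ and in $\psi_j$.
\end{lem}
\begin{proof}
Consider the flow $t\mapsto(\pi t/L_j,\omega t/L_j)_j$ on $\T^{2q}$, where $\T=\R/2\pi\Z$. Every half orbit is dense in a subtorus. By \eqref{eq:rel}, each nontrivial Fourier coefficient of the Haar measure of this subtorus vanishes for large $k$. So the subtori converge to $\T^{2q}$.

Hence there are arbitrarily large $t$ for which, for all $j$, the number $t_j=(t-\log|\kappa_j|)/L_j$ is close to an integer $n_j$ with $(-1)^{n_j}\kappa_j>0$, and $\omega t_j$ is close to $\psi_j$. Put $\eps=e^{-t}$ and pass to a convergent subsequence.
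\end{proof}

\section{Secondary tangencies and cycles}\label{sec:sec}

In this section $f_\ba$ is an analytic family of area preserving maps of the plane, and all saddles are fixed points. A set of saddles is \emph{related} if, for any two of them $P,P'$, equal or not, $W^u(P)$ meets $W^s(P')\setminus\{P'\}$ transversally.

Given a tangency, let $w_n(x)$ be the iterates of $(x,s(x))$ for $n\ge0$, and those of $(x,u(x))$ for $n<0$. We call $(\partial_xw_n)_{n\in\Z}$ its \emph{tangent sequence}. We say that tangencies \emph{converge} if their parameters, points and coefficients $c$ converge, and their tangent sequences converge in $\ell^1$.

\begin{lem}\label{lem:second}
Let $P,P',\hat P,\hat P'$ belong to a related set. Suppose that $W^u(P)$ and $W^s(P')$ have a quadratic tangency at $\ba_0$, with splitting $\Delta$. In each of the following cases there are quadratic tangencies between $W^u(\hat P)$ and $W^s(\hat P')$, at parameters $\ba_k$ and with splittings $\Delta_k$, which converge to the given one.
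\begin{enumerate}
\item[(a)] If $d\Delta(\ba_0)\ne0$, we can have $\ba_k\ne\ba_0$ and $d\Delta_k(\ba_k)\to d\Delta(\ba_0)$.
\item[(b)] Suppose that $\Delta$ vanishes on an analytic submanifold $\Sigma\ni\ba_0$, that $\lambda'<0$, and that $\mathsf r=L/L'$ has $d\mathsf r|_\Sigma\ne0$ at $\ba_0$. Then we can have $\ba_k\in\Sigma$ and $d\Delta_k|_\Sigma\ne0$, with the line spanned by $d\Delta_k|_\Sigma$ converging to the one spanned by $d\mathsf r|_\Sigma$.
\end{enumerate}
Here $\lambda,\lambda'$ are the multipliers of $P,P'$, and $L,L'$ are the logarithms of their moduli.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:base} to the segments which start on an arc of $W^u(\hat P)$ transverse to $W^s(P)$. We obtain arcs of $W^u(\hat P)$ of the form $y=u(x;\ba)+\lambda(\ba)^{-n}(\chi(x;\ba)+o(1))$, with $\chi\ne0$, on a fixed complex domain. We obtain arcs of $W^s(\hat P')$ in the same way. The splitting between them is
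\begin{equation}\label{eq:split}
\Delta_{n,n'}=\Delta+C\lambda^{-n}+C'\lambda'^{-n'}+o\big(|\lambda|^{-n}+|\lambda'|^{-n'}\big),
\end{equation}
where $C$ and $C'$ are nonvanishing holomorphic functions of $\ba$.

Along the new unstable arcs, the first $n$ backward terms of the tangent sequence converge termwise, and they are dominated by a fixed geometric sequence. The remaining ones are $\OO(\lambda^{-n})$ times a fixed summable sequence. The same holds for the stable arcs. So any zeros of $\Delta_{n,n'}$ which tend to $\ba_0$, as $n,n'\to\infty$, give convergent tangencies.

In case (a) such zeros exist by the implicit function theorem. If $n'\gg n$, then $\Delta_{n,n'}(\ba_0)\ne0$.

In case (b), choose $n'$ with $|n'-n\mathsf r(\ba_0)|\le2$ and with the parity which gives opposite signs to the two main terms in \eqref{eq:split}. In a chart of $\Sigma$ write $\ba=\ba_0+\alpha/n$. Along a subsequence, uniformly for bounded complex $\alpha$,
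\[
\lambda(\ba_0)^n\Delta_{n,n'}\longrightarrow C_1e^{-dL(\alpha)}+C_2e^{-\mathsf r\,dL'(\alpha)},\qquad C_1C_2<0 .
\]
We have $dL-\mathsf r\,dL'=L'\,d\mathsf r\ne0$. So the limit vanishes on a real hyperplane, where its differential is a nonzero multiple of $d\mathsf r$. These zeros persist for large $n$.
\end{proof}

\begin{prop}\label{prop:cycle}
Suppose that two saddles of a related set have a quadratic tangency at $\ba_0$, with splitting $\Delta$. Let $P_1,\dots,P_q$, $q\ge2$, be saddles of this set with negative multipliers, such that
\[
d\Delta,\ d(L_2/L_1),\ \dots,\ d(L_q/L_1)
\]
are independent at $\ba_0$. Then there is a tangency, arbitrarily close to the given one, at a parameter where the numbers $1/L_j$ are rationally independent. Moreover, there is a sequence of cycles on $P_1,\dots,P_q$, with independent $d\Delta_1,\dots,d\Delta_q$, all of whose tangencies converge to it.
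\end{prop}
\begin{proof}
Put $P_0=P_q$ and $\mathsf r_j=L_{j-1}/L_j$ for $1\le j<q$. By Lemma~\ref{lem:second}(a), we may assume that the given tangency is between $W^u(P_0)$ and $W^s(P_1)$. Call its splitting $\Delta_1$. The map $(\mathsf r_1,\dots,\mathsf r_{q-1})$ is a submersion on $\{\Delta_1=0\}$. So we can move slightly along this hypersurface to make the $1/L_j$ rationally independent.

Suppose that we have $j<q$ tangencies, and that $d\Delta_1,\dots,d\Delta_j,d\mathsf r_j,\dots,d\mathsf r_{q-1}$ are independent. Apply Lemma~\ref{lem:second}(b) to the $j$-th tangency, on $\Sigma=\{\Delta_1=\dots=\Delta_j=0\}$. It gives a tangency between $W^u(P_j)$ and $W^s(P_{j+1})$, as close as we like to the $j$-th one. Its differential $d\Delta_{j+1}$ can replace $d\mathsf r_j$ in the list. After $q-1$ steps the cycle is closed.
\end{proof}

\section{Cycles in products of H\'enon maps}\label{sec:henon}

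In this section we prove Proposition~\ref{prop:gain}. We work near the line $a_n\equiv a$, $b_n\equiv1$, which we call the \emph{H\'enon line}. On it the base recurrence is
\begin{equation}\label{eq:henon}
X_{n-1}+X_{n+1}=X_n^2-a .
\end{equation}

\subsection{Related saddles and a first tangency}
A sequence of signs $\sigma_n=\pm1$ is \emph{admissible} if there is no $n$ with $\sigma_{n-1}=\sigma_{n+1}=-1$. Let $a\ge5$ and $\rho=1+\sqrt{1+a}$, so that $\rho^2=a+2\rho$ and $a-\rho>3/4$. For admissible $\sigma$, the map
\[
X_n\mapsto\sigma_n\sqrt{a+X_{n-1}+X_{n+1}}
\]
sends the set $\{3/2\le\sigma_nX_n\le\rho\text{ for all }n\}$ into itself, with Lipschitz constant $2/3$. Its fixed point is an orbit of \eqref{eq:henon}.

The linearized equation $2X_n\xi_n=\xi_{n-1}+\xi_{n+1}$ is diagonally dominant. Therefore the orbit is analytic in $a$, and the linearized equation has no nonzero bounded solution. In particular, a periodic $\sigma$ gives a saddle $P_\sigma$. Its unstable solution has $\xi_{n+1}/\xi_n$ of the sign of $X_n$, so the sign of its multiplier is the product of the $\sigma_n$ over a period.

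By contraction, sequences which agree for large $n$ give asymptotic orbits. Joining two periodic sequences by a block of plus signs, we obtain a heteroclinic orbit. It is transverse, since there are no bounded linearized solutions. By the inclination lemma, any finite set of at least two such saddles is related, for an iterate which fixes them. Let $P_+$ be the fixed point $X_n\equiv\rho$.

\begin{lem}\label{lem:first}
For some $a_*\in(5,8)$, the point $P_+$ has a quadratic homoclinic tangency with $\partial_a\Delta\ne0$. The numbers $\xi_n=\partial X_n/\partial X_0$ of its tangent sequence satisfy $\sum_{n\ne0}|\xi_n|<5/6$.
\end{lem}
\begin{proof}
Fix $X_0=x\in[-1,1]$ and solve for $(X_n)_{n\ge1}$, with signs $-,+,+,\dots$, by the same contraction. This gives an arc of $W^s(P_+)$. The reflection $n\mapsto-n$ gives an arc of $W^u(P_+)$. In the chart $(X_0,Y_0)$,
\[
s-u=D(x,a):=x^2-a-2X_1(x,a),\qquad X_1=-\sqrt{a+x+X_2}\le-\sqrt{11/2}.
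\]
The ratios $\xi_n/\xi_{n-1}=(2X_n-\xi_{n+1}/\xi_n)^{-1}$ have modulus at most $2/5$, and $|\xi_1|<1/4$. This gives the bound on $\sum|\xi_n|$.

Differentiating \eqref{eq:henon} and taking suprema over $n\geq1$, we get $|\partial_x^2X_n|\le1/8$ and $|\partial_aX_n|\le1$. Then $|\partial_aX_1|\le1/|X_1|<1/2$. Hence $\partial_x^2D>0$, $\partial_aD<0$ and $\pm\partial_xD(\pm1,a)>0$. So $D$ has a unique critical value $\Delta(a)$, and $\partial_a\Delta<0$.

For $a=5$ we have $D\ge x^2-5+2\sqrt{13/2+x}>0$; the last inequality is equivalent to $1+4x+10x^2-x^4>0$. For $a=8$ we have $D(0,8)\le-8+2\sqrt{12}<0$. Thus $\Delta$ changes sign.
\end{proof}

Take $\varrho_n\equiv1$ and $\phi_n\equiv\phi$ in \eqref{eq:model}, and $\gamma=0$. Summing the second equation along the two arcs of any tangency, we find from \eqref{eq:su} that
\begin{equation}\label{eq:v}
v=\sum_{n\in\Z}e^{-in\phi}\xi_n .
\end{equation}
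This does not depend on the $\psi_j$, and it is continuous under convergence of tangencies. Since $\xi_0=1$, it is nonzero, for every $\phi$, for all tangencies close to the one of Lemma~\ref{lem:first}.

\subsection{Independent multipliers}
Let $p\ge2$ and $N=8p$. We define admissible $N$-periodic sequences by the positions of their minus signs in one period:
\[
\sigma^0:\{0\},\qquad \sigma^j:\{0,\,2p+j,\,4p+j\}\quad(1\le j\le p),\qquad \sigma^{p+1}:\{0,\,2p+1,\,2p+2\}.
\]
The corresponding saddles have negative multipliers, and they persist for $p$-periodic $(a_n,b_n)$ near the H\'enon line. Let $L_0,\dots,L_{p+1}$ be the logarithms of the moduli of their multipliers over $N$ steps.

\begin{lem}\label{lem:rank}
At all points $a\ge5$ of the H\'enon line, except for a discrete set, the differentials of $L_1/L_0,\dots,L_{p+1}/L_0$ with respect to $(a_n,b_n)$ are independent. For $p=2$, their restrictions to $\{a_1=a_2\}$ have rank two, again outside a discrete set. Moreover, $L_j/L_0$ is not constant on the H\'enon line for $1\le j\le p$.
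\end{lem}
\begin{proof}
By analyticity it suffices to consider large $a$. In the variables $x_n=X_n/\sqrt{a_n}$, the base recurrence reads
\[
x_n^2=1+\beta_n^-x_{n-1}+\beta_n^+x_{n+1},\qquad \beta_n^-=\frac{b_{n-1}\sqrt{a_{n-1}}}{a_n},\quad \beta_n^+=\frac{b_n\sqrt{a_{n+1}}}{a_n}.
\]
On the H\'enon line, $\beta_n^\pm=\tau:=a^{-1/2}$. The multiplier is $\prod_n(\pi_n/\beta_n^+)$, where $\pi_n=2x_n-\beta_n^-\beta_{n-1}^+/\pi_{n-1}$. We have $x_n=\sigma_n\big(1+\frac12\beta_n^-\sigma_{n-1}+\frac12\beta_n^+\sigma_{n+1}\big)+\OO_2(\beta)$. Inserting this in $\log|x_n|=\frac12\log(1+\beta_n^-x_{n-1}+\beta_n^+x_{n+1})$, we obtain
\begin{equation}\label{eq:L}
L_\sigma=C+\sum_{n=1}^N\Big(\tfrac12u_n\sigma_n+\tfrac14w_n\sigma_n\sigma_{n+1}-\tfrac12\beta_n^-\beta_n^+\sigma_{n-1}\sigma_{n+1}\Big)+\OO_3(\beta).
\end{equation}
Here the remainder is analytic in $\beta$, the term $C=\sum\log(2/\beta_n^+)+\OO_2(\beta)$ does not depend on $\sigma$, and
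\[
u_n=\beta_{n+1}^-+\beta_{n-1}^+,\qquad w_n=u_nu_{n+1}-\beta_{n-1}^+\beta_{n+2}^- .
\]
Up to $\OO_3$, an isolated minus sign at $j$ changes \eqref{eq:L} by an amount $\delta_j=-u_j+\OO_2$, which is $p$-periodic in $j$. An isolated pair at $j,j+1$ changes it by $\delta_j+\delta_{j+1}+w_j$. Thus
\[
E_j:=L_j-L_0=-2u_j+\OO_2\quad(1\le j\le p),\qquad E_*:=L_{p+1}-L_0-\tfrac12(E_1+E_2)=w_1+\OO_3 .
\]
In particular, $L_j/L_0$ tends to $1$ along the H\'enon line without being equal to $1$. This proves the last claim.

We now use the coordinates $(\log a_n,\log b_n)$. In them the covectors $\alpha_j^-=d\log\beta_{j+1}^-$ and $\alpha_j^+=d\log\beta_{j-1}^+$ are constant. Their common kernel is the line $d\log a_n\equiv2\,d\log b_n\equiv\text{const}$. So the only linear relation among them is $\sum\alpha_j^-=\sum\alpha_j^+$.

We have $L_0\asymp|\log\tau|$ and $dL_0=\OO(1)$. Therefore, as $\tau\to0$,
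\begin{align*}
\tau^{-1}L_0\,d(E_j/L_0)&\to-2(\alpha_j^-+\alpha_j^+),\\
\tau^{-2}L_0\,d(E_*/L_0)&\to2(\alpha_1^-+\alpha_1^+)+2(\alpha_2^-+\alpha_2^+)-(\alpha_1^++\alpha_2^-).
\end{align*}
Suppose that $\sum t_j(\alpha_j^-+\alpha_j^+)+t(\alpha_1^++\alpha_2^-)=t'\sum(\alpha_j^--\alpha_j^+)$. The terms with $j=1$ give $t=-2t'$, and those with $j=2$ give $t=2t'$. So all the coefficients vanish, and the limits are independent.

If $p=2$ and $a_1=a_2$, then $\alpha_1^+=\alpha_2^-$ and $\alpha_2^+=\alpha_1^-$, while $\alpha_1^-$ and $\alpha_2^-$ remain independent. Hence $\alpha_1^-+\alpha_1^+$ and $\alpha_1^++\alpha_2^-$ are independent.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gain}}
Let $\mathcal S\subset\HH_2$ be the set of maps with $a_1=a_2$. We show that
\[
\mathcal S\subset\RR(\HH_1),\qquad \HH_2\subset\RR(\mathcal S),\qquad \HH_{p+1}\subset\RR(\HH_p)\quad(p\ge2).
\]
By Lemma~\ref{lem:trans}, this is enough. In all cases we take $\phi_n\equiv\phi$, so the fiber angle at every saddle is $\omega=N\phi$. Since $\RR$ is closed, we need only treat target maps with $\sum\phi_j\notin2\pi\Z$.

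\subsubsection{The first inclusion}
The maps of $\HH_1$ are reversed by $R(X,Y,Z)=(X,-Y,-\bar Z)$. We take $b=1$ and $\phi/\pi$ irrational. The sequences $\sigma^0$ and $\sigma^2$ defined for $p=2$, $N=16$, are even in $n$. So their saddles are fixed by $R$.

Lemmas~\ref{lem:first} and~\ref{lem:second}(a) give tangencies between these two saddles at parameters $a^{(k)}\to a_*$, $a^{(k)}\ne a_*$. Together with their mirror images, they form cycles as in Proposition~\ref{prop:resc}(b), and their couplings are nonzero by \eqref{eq:v}.

By Lemma~\ref{lem:rank}, the ratio of the two logarithms takes each value only finitely often along the sequence $a^{(k)}$. Since $\omega/\pi$ is irrational, a relation \eqref{eq:rel} holds for at most one value of this ratio. So Lemma~\ref{lem:kron} applies, and as $k\to\infty$ we can approximate any $b_1,b_2,\phi_1,\phi_2$. The values $a_1=a_2$ and $\gamma$ are arbitrary, and $\varrho_1=\varrho_2$ can be normalized to $1$. Thus $\mathcal S\subset\RR(\HH_1)$.

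\subsubsection{The other two inclusions}
Let $q=2$ in the case of $\mathcal S$, and $q=p+1$ in the case of $\HH_p$. By Lemma~\ref{lem:second}(a), tangencies with $d\Delta\ne0$ accumulate at $a_*$ along the H\'enon line. We take one of them outside the discrete set of Lemma~\ref{lem:rank}.

There the differentials $d(L_j/L_0)$ span a space of dimension $q$. So $q-1$ of them, together with $d\Delta$, are independent. Proposition~\ref{prop:cycle} gives cycles of length $q$ with independent splittings. Their saddles lie on distinct orbits, because the ratios are independent. All their tangencies converge to a single one, which has nonzero coupling and rationally independent $1/L_j$.

The base dynamics does not depend on $\phi$. We choose $\phi$ so that $\omega/\pi$ is outside the field generated over $\Q$ by the limit values of the $L_j$. Then no relation \eqref{eq:rel} holds in the limit, and Lemma~\ref{lem:kron} applies.

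Proposition~\ref{prop:resc}(a) now gives model maps with arbitrary $a_j$ and $\gamma$, and with $b_j,\phi_j$ as close as we like to any given values. The amplitudes $\varrho_j$ all converge to the same positive number, which we normalize to $1$. Hence we obtain all of $\HH_q$. \qed

\section{The cometary regime}\label{sec:comet}

In this section we prove Proposition~\ref{prop:entry}. We show that the 3-body problem is a weakly coupled family whose base has a tangency with nonzero coupling.

\subsection{Reduction to a weakly coupled family}\label{sec:red}
We use Poincar\'e variables $(l,L,\be)$ for the binary. Here $l$ is the mean longitude, the Keplerian energy is $-1/(2L^2)$, and the angular momentum is $L-|\be|^2/2$. The symplectic form is $dl\wedge dL+d\be_1\wedge d\be_2$ and, at $L=1$,
\begin{equation}\label{eq:q}
\bq=e^{il}+\tfrac12\bar\be\,e^{2il}-\tfrac32\be+\OO_2(\be).
\end{equation}
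Write $\bQ=re^{i\alpha}$ and $\Gamma=r^2\dot\alpha$, and put
\[
\eta=m'/\nu,\qquad \vartheta=l-\alpha,\qquad L=1-\eta\Lambda,\qquad \be\,e^{-i\alpha}=\eta\zeta .
\]
The integral of angular momentum reads $\Gamma=\Theta+\Lambda+\eta|\zeta|^2/2$. After division by $m'$, the reduced symplectic form and the Hamiltonian $H+\nu/2$ become
\[
d\Lambda\wedge d\vartheta+dr\wedge d\dot r+\eta\,d\zeta_1\wedge d\zeta_2,\qquad
-\Lambda+\frac{\dot r^2}2+\frac{\Gamma^2}{2r^2}-\frac1r-\nu W_\mu+\OO(\eta).
\]
The Hamiltonian depends on $\zeta$ only through $\eta\zeta$ and $\eta|\zeta|^2$. Therefore the vector field is analytic at $\eta=0$. There it is the restricted circular problem, with $\bq=e^{is}$ at time $s$, together with
\begin{equation}\label{eq:zeta}
\frac{d}{ds}\big(e^{i\alpha}\zeta\big)=2i\nu\,\partial_{\bar\be}W_\mu\big|_{\be=0}.
\end{equation}
On the section $\dot r=0$, the energy determines $r$. So, for fixed $\Theta$, the return map is a weakly coupled family, with $w=(\Lambda,\vartheta)$ and $\ba=\mu$. For $\eta>0$, the coordinates $(w,\sqrt\eta\,\zeta)$ are canonical.

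\subsection{The limit of long periods}
Consider the parabola with angular momentum $G$ and pericenter on the positive real axis,
\begin{equation}\label{eq:par}
\bQ_0(s)=\frac{G^2}2(1+i\tau)^2,\qquad s=\frac{G^3}2\Big(\tau+\frac{\tau^3}3\Big).
\end{equation}
We define the Melnikov potentials, with $\bq$ given by \eqref{eq:q} at $l=s+t$, by
\[
\LL_0(t,G)=\int_\R W_0(\bQ_0(s),\bq)\big|_{\be=0}\,ds,\qquad \LL_1(t,G)=\int_\R2\,\partial_{\bar\be}W_0(\bQ_0(s),\bq)\big|_{\be=0}\,ds .
\]
Let $T(E)=2\pi(-2E)^{-3/2}$ be the Keplerian period. For $n\in\mathbb N$ define $E_n$ by $T(E_n)=2\pi n$. We take
\[
\Theta=G-E_n,\qquad \mu=k'/T'(E_n),\qquad t=\vartheta+\pi+\tfrac12T(\Lambda),\qquad y=T'(E_n)(\Lambda-E_n).
\]
The chart $(t,y)$ preserves the area up to a constant factor.

\begin{lem}\label{lem:kepler}
Fix $G>2$. As $n\to\infty$, the base map converges to
\begin{equation}\label{eq:kepler}
y'=y-k'\partial_t\LL_0(t,G),\qquad t'=t+y',
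\end{equation}
and the fiber map satisfies $\omega/\mu\to\partial_G\LL_0(t,G)$ and $V/\mu\to-i\LL_1(t,G)$. The convergence holds with all derivatives on compact sets of $(t,y,k')\in\T\times\R\times(0,\infty)$.
\end{lem}
\begin{proof}
We use the osculating elements of the third body: the energy $E$, the angular momentum $\Gamma$, the argument of pericenter $\varpi$, and the time of pericenter $s_0$. Let $r_0(E,\Gamma)$ be the pericenter distance. The Keplerian motion is $\bQ=e^{i\varpi}z(\mathrm u)^2$, where
\[
z=\sqrt{r_0}\cos\varkappa\mathrm u+\frac{i\Gamma}{2\sqrt{r_0}}\frac{\sin\varkappa\mathrm u}\varkappa,\qquad \varkappa^2=-\frac E2,\qquad s-s_0=\int_0^{\mathrm u}|z|^2 .
\]
A revolution between apocenters is contained in $|\varkappa\mathrm u|\le2$. There $|z|\asymp1+|\mathrm u|$ and $|\bQ|\asymp h:=(1+|s-s_0|)^{2/3}$. The functions $\cos\varkappa\mathrm u$ and $\sin\varkappa\mathrm u/(\varkappa\mathrm u)$ are entire in $E\mathrm u^2$. Hence, at fixed $s$, each derivative in $E$ costs a factor $\OO(h)$, while derivatives in $\Gamma,\varpi,s_0$ cost $\OO(1)$. Since $W_\mu=\OO(|\bQ|^{-3})$, its derivatives of order $j$ in $E$, and of any order in the other elements, are $\OO(h^{j-3})$, uniformly as $E\to0$.

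The elements satisfy Hamilton's equations for $-\nu W_\mu$. Only the equation for $s_0$ contains $\partial_EW_\mu$. So all the right-hand sides, and that of \eqref{eq:zeta}, are $\mu\,\OO(h^{-2})$, and $h^{-2}$ is integrable in $s$. The same bound holds for their derivatives with respect to $T'(E_n)(E-E_n)$, $\Gamma$, $\varpi$, $s_0$ and $k'$, because $h/T'(E_n)=\OO(|E_n|^{3/2})$.

By Gronwall's lemma and dominated convergence, the increments over one revolution, divided by $\mu$, converge with all derivatives to the corresponding integrals along the parabola. With $t=s_0-\varpi$, the limits for $E$ and $\varpi$ are $-\partial_t\LL_0$ and $-\partial_G\LL_0$. The limit for $e^{i\alpha}\zeta$ is $ie^{i\varpi}\LL_1$. The variation of the endpoints does not contribute, since the integrands tend to zero there.

On the section we have $\alpha=\varpi+\pi$, $s=s_0\mp T(E)/2$, and $\Lambda=E+\OO(\mu|E|^3)$. So the coordinate $t$ is indeed $s_0-\varpi+o(1)$, and the next value of $t$ is obtained by adding $T(E')+o(1)=2\pi n+y'+o(1)$. This gives \eqref{eq:kepler}. The formulas for $\omega$ and $V$ follow from the increments of $\varpi$ and of $e^{i\alpha}\zeta$.
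\end{proof}

The next lemma is proved in Appendix~\ref{app:mel}. Put $A_G=\sqrt{\pi/8}\,G^{-1/2}e^{-G^3/3}$.

\begin{lem}\label{lem:mel}
The function $\LL_0$ is even in $t$. As $G\to\infty$, uniformly in $t$ and with any fixed number of $t$-derivatives,
\begin{align*}
-\partial_t\LL_0&=A_G(\sin t+o(1)), & \partial_G\LL_0&=-\tfrac{3\pi}2G^{-4}(1+o(1)), & \partial_t\partial_G\LL_0&=\OO(G^2A_G),\\
\partial_t\LL_1&=12iG^2A_G(e^{-it}+o(1)), & \LL_1&=\OO(G^{-5}).
\end{align*}
\end{lem}

\subsection{A tangency}
\begin{lem}\label{lem:std}
For some $k>0$, the map $y'=y+k\sin t$, $t'=t+y'$ of $\T\times\R$ has a quadratic homoclinic tangency to the saddle $(0,0)$, with $\partial_k\Delta\ne0$. The numbers $\xi_n=\partial t_n/\partial t_0$ of its tangent sequence satisfy $\sum_{n\ne0}|\xi_n|<1/2$.
\end{lem}
\begin{proof}
Let $k=4\pi J+\varsigma$, with $J$ a large integer and $|\varsigma|\le10$. For $t_0=x$ near $\pi/2$, solve
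\[
k\sin t_1=-2\pi J+t_0-2t_1+t_2,\qquad k\sin t_n=t_{n-1}-2t_n+t_{n+1}\quad(n\ge2),
\]
by contraction near $t_1=-\pi/6$, $t_n=0$. Then $t_n\to0$ and $\sum_{n\ge1}|\partial_xt_n|=\OO(1/k)$. Also $t_1=-\pi/6+\OO(1/k)$, with derivatives in $(x,\varsigma)$.

This solution gives the stable arc $y=t_1-x+2\pi J-k\sin x$. Its reflection $t_{-n}=t_n$ gives the unstable arc $y=x-t_1-2\pi J$. Their difference has a nondegenerate critical point near $\pi/2$. The critical value is $-4\pi/3-\varsigma+\OO(1/k)$, in $C^1$ with respect to $\varsigma$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:entry}}
We fix the tangency of Lemma~\ref{lem:std}. By Lemma~\ref{lem:mel}, it persists for the map \eqref{eq:kepler} when $G\ge G_0$, with $k'A_G$ close to $k$. By Lemma~\ref{lem:kepler}, it then persists for the base map of the 3-body problem when $n$ is large. It still unfolds with $\mu$, and its tangent sequence changes little in $\ell^1$. It is a cycle of length one.

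The fiber angle $\omega_*$ at the saddle satisfies $\omega_*/\mu\to\partial_G\LL_0(0,G)\ne0$ as $n\to\infty$. The center of the rotation $A$ tends to $\zeta_*=\LL_1(0,G)/\partial_G\LL_0(0,G)=\OO(1/G)$. We move the origin of the fiber to this center. Then $V$ vanishes at the saddle, and $V/\mu\to-i\mathcal M(t)$, where $\mathcal M=\LL_1-\zeta_*\partial_G\LL_0$. By Lemma~\ref{lem:mel},
\begin{equation}\label{eq:M}
\partial_t\mathcal M=12iG^2A_G\big(e^{-it}+o(1)\big)\qquad(G\to\infty).
\end{equation}

Write the isometry $\mathsf S_x\mathsf U_x$ as $\zeta\mapsto e^{i\theta(x)}\zeta+B(x)$. By the definition of $\mathsf S_x$ and $\mathsf U_x$,
\[
B(x)=\sum_{j\in\Z}e^{i\theta_j(x)}V(w_j(x)),\qquad \theta_j=-(j+1)\omega_*+\sum_{l>j}\big(\omega(w_l(x))-\omega_*\big).
\]
The terms $V(w_j)$ and $\partial_xV(w_j)$ are $\OO(\mu)$ times a geometrically decaying sequence. Also $\theta_j=\OO(\mu(1+|j|))$ and $\partial_x\theta_j=\OO(\mu)$. Hence, at the tangency,
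\[
B'/\mu\longrightarrow-i\sum_{j\in\Z}\partial_t\mathcal M(t_j)\,\xi_j\qquad(n\to\infty).
\]
If $G_0$ is large, \eqref{eq:M} and Lemma~\ref{lem:std} show that the term $j=0$ dominates this sum. So $B'\ne0$ for large $n$.

Let $\psi$ be a limit phase in \eqref{eq:adm}, with $\psi+\theta\notin2\pi\Z$. By \eqref{eq:su}, the coupling $v$ is, up to a rotation, the $x$-derivative of $\mathsf S_x\mathsf U_x\zeta$ at the fixed point of $e^{i\psi}\mathsf S_x\mathsf U_x$. That is,
\[
|v|=\Big|B'+i\theta'B\,\frac{e^{i(\psi+\theta)}}{1-e^{i(\psi+\theta)}}\Big| .
\]
Since $B'\ne0$, this vanishes for at most one $\psi$.

We use even passage lengths $n_1$, and $\eps=\lambda^{-n_1}$. The available phases $\psi$ are then $2|\omega_*|$-dense in the circle, and at most two of them are excluded. For each of the others, Proposition~\ref{prop:resc}(a) gives all the model maps with $q=1$, with angle $\psi+\theta$, with a fixed $b\ne0$, and with arbitrary $a$ and $\gamma>0$. The conjugacies of Section~\ref{sec:outline} normalize $\varrho$ to $1$ and make $b$ arbitrary, possibly reversing the angle.

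For large $n$ and small $\eta$, the parameters and all the orbits used belong to the range defining $\FF_{G,\delta}$. Finally, $\omega_*\to0$ as $n\to\infty$, so the angles obtained are dense. Since $\RR(\FF_{G,\delta})$ is closed, it contains $\HH_1$. \qed

\appendix
\section{The Melnikov potentials}\label{app:mel}
We prove Lemma~\ref{lem:mel}. The formulas agree with those of \cite{DKRS}. Let $p_j=4^{-j}\binom{2j}j$. For $|\bq|<|\bQ|$,
\[
W_0=\frac1{|\bQ|}\sum_{j+k\ge2}p_jp_k\Big(\frac\bq\bQ\Big)^j\Big(\frac{\bar\bq}{\bar\bQ}\Big)^k .
\]
On the parabola \eqref{eq:par} we have $ds/|\bQ_0|=G\,d\tau$. Put
\[
C_{jk}=p_jp_k\,G\Big(\frac2{G^2}\Big)^{j+k},\qquad I_{jk}(n)=\int_\R\frac{e^{ins(\tau)}\,d\tau}{(1+i\tau)^{2j}(1-i\tau)^{2k}} .
\]
These integrals are real, and $I_{jk}(-n)=I_{kj}(n)$. Using \eqref{eq:q}, we obtain
\[
\LL_0=\sum C_{jk}I_{jk}(j-k)e^{i(j-k)t},\qquad \LL_1=\sum(j-3k)\,C_{jk}I_{jk}(j-k+1)e^{i(j-k+1)t}.
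\]
In particular, $\LL_0$ is even.

For $n=0$ the integrals do not depend on $G$ and are bounded by $\pi$. The mean of $\LL_0$ is therefore a power series in $1/G$, with first term $C_{11}I_{11}(0)=\pi/(2G^3)$. The mean of $\LL_1$ is $\OO(G^{-5})$.

For $n\ge1$, move the contour to $\tau=x+i(1-G^{-3/2})$. On it $|1+i\tau|\ge G^{-3/2}$, $|1-i\tau|\ge1$, and $\re(is)\le-G^3/3+1/2-G^3x^2/4$. Hence
\begin{equation}\label{eq:Ibound}
|C_{jk}I_{jk}(n)|\le C\,2^{j+k}G^{j-2k-1/2}e^{-n(G^3/3-1/2)} .
\end{equation}
A derivative in $G$ costs a factor $\OO((j+k+n)G^2)$. In both series, and in their complex conjugates, the terms with harmonic $n\geq1$ have $j\le k+n+1$. So \eqref{eq:Ibound} is summable, and the harmonics with $|n|\ge2$ are negligible.

By \eqref{eq:Ibound}, the first harmonic of $\LL_0$ is dominated by the terms $(j,k)=(2,1)$ and $(1,2)$. That of $\LL_1$ is dominated by $(j,k)=(0,2)$. The other terms are smaller by a factor $\OO(1/G)$. To evaluate the dominant ones, put $\tau=i+G^{-3/2}\mathrm u$, so that $is=-G^3/3-\mathrm u^2/2+\OO(G^{-3/2}\mathrm u^3)$. Then
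\[
I_{2k}(1)\sim4^{-k}G^{9/2}e^{-G^3/3}\int_{\R-i}\mathrm u^{-4}e^{-\mathrm u^2/2}\,d\mathrm u=4^{-k}\frac{\sqrt{2\pi}}3G^{9/2}e^{-G^3/3}.
\]
So the first harmonics of $\LL_0$ and $\LL_1$ are $A_G\cos t$ and $-12G^2A_Ge^{-it}$, up to relative errors $o(1)$. The lemma follows. \qed

\section{Proof of Proposition~\ref{prop:dense}}\label{app:dense}
We follow the method of \cite{Tur03}, with $\gamma=1$. Let $\mathcal G$ be the semigroup generated by the maps
\[
(X,Y,Z)\mapsto(-Y/b,\ bX,\ e^{i\phi}Z)
\]
composed with the time-one maps of the Hamiltonians
\[
\tfrac13\sigma^3X^3+\tfrac12dX^2+MX+\sigma XZ_2,\qquad \sigma\ne0 .
\]
An element of $\mathcal G$ is the period map of a recurrence \eqref{eq:gen} with $c_j=\sigma_j^3$, $\sfs_j=\sigma_j$ and $\sfu_j=0$. After a small change of one angle, Lemma~\ref{lem:norm} conjugates it to an element of some $\HH_q$. So it is enough to approximate $g$ by elements of $\mathcal G$.

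Let $\mathfrak g$ be the set of polynomial Hamiltonians whose time-$t$ maps, for both signs of $t$, are $C^\infty$ limits of elements of $\mathcal G$ on the compact sets where they are defined. By the product formulas for the flow of a sum and of a commutator, $\mathfrak g$ is a Lie algebra.

Letting $\sigma\to0$, and using that $(X,Y)\mapsto(-Y,X)$ has order four, we see that the closure of $\mathcal G$ contains all the rotations of $Z$ and all the affine symplectic maps of $(X,Y)$. Conjugating by $Z\mapsto-Z$, we see that it contains the time-one maps of $\frac13\sigma^3X^3\pm\sigma XZ_2$. These commute, so $X^3$ and $XZ_2$ belong to $\mathfrak g$.

Brackets of $XZ_2$ with $|Z|^2$ and $Y^2$ give all the $XZ_j$ and $YZ_j$. Further brackets give all polynomials of degree at most two. The homogeneous polynomials of degree $k$ form an irreducible module under the quadratic ones. So $\mathfrak g$ contains all of them as soon as it contains $X^k$. Since $X^3\in\mathfrak g$, and $\{X^2Y,X^k\}$ is a nonzero multiple of $X^{k+1}$, induction shows that $\mathfrak g$ contains every polynomial.

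Finally, the maps $x\mapsto t^{-1}(g(tx)-g(0))+tg(0)$, followed by a path of linear symplectic maps, join $g$ to the identity through symplectic embeddings of a ball slightly larger than $\mathbb B$. The images are simply connected, so this isotopy is generated by a time dependent Hamiltonian. We approximate it by Hamiltonians which are polynomial in space and piecewise constant in time. Their flows are limits of elements of $\mathcal G$, and so is $g$. \qed

\end{document}
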